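\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Om}{\Omega}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Greene--Krantz conjecture under Condition R]{The Greene--Krantz conjecture for domains satisfying Condition R in $\mathbb C^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

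\begin{abstract}
We classify the smoothly bounded pseudoconvex domains in $\C^N$ which satisfy Bell's Condition R and have a noncompact automorphism group. Nothing is assumed about the type of the boundary, the analytic discs it contains, or the way orbits approach it. Every such domain is biholomorphic, smoothly up to the boundary, to an ellipsoid defined by a balanced polynomial. As a consequence, the Greene--Krantz conjecture holds under Condition R in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Since Poincar\'e, automorphism groups have been a basic tool for telling domains in $\C^N$ apart, and it is a classical problem to find all domains for which this group is large. For a bounded domain $\Om$, the Lie group $\Aut(\Om)$ is noncompact exactly when some orbit accumulates at a boundary point. If that point is strongly pseudoconvex, $\Om$ is biholomorphic to the ball, by the theorem of Wong and Rosay (\cite{Wo}, \cite{Ro}).

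This paper treats weakly pseudoconvex domains with smooth boundary, where the subject has been guided by two conjectures (see the survey \cite{IK}). The first, due to Greene and Krantz \cite{GK}, says that orbits can accumulate only at points of finite type in the sense of D'Angelo \cite{DA}. The second goes back to Bedford and Pinchuk. It says that the following domains are the only ones of finite type with noncompact group.

\begin{Def}
Let $\lambda_1,\dots,\lambda_n>0$. A real polynomial $P$ on $\C^n$ is \emph{balanced} with these weights if
\[
P(z)=\sum_{\lambda\cdot\alpha=\lambda\cdot\beta=1}c_{\alpha\beta}z^\alpha\bar z^\beta .
\]
If moreover $P(z)>0$ for $z\ne0$, which forces every $1/\lambda_j$ to be an integer, we call
\[
\mathcal E_P=\{(z,w)\in\C^n\times\C:\ |w|^2+P(z)<1\}
\]
a \emph{polynomial ellipsoid}.
\end{Def}

Bedford and Pinchuk obtained this classification for finite type domains of Levi corank at most one \cite{BP1}, and for convex domains of finite type \cite{BP2}. Zimmer extended it to smooth convex domains on which orbits accumulate at two different complex faces, or converge nontangentially in a uniform way \cite{Z1}. He also identified a pseudoconvex domain of finite type with a weighted homogeneous model when there are two accumulation points \cite{Z2}. Hyperbolic accumulation points were treated by S.-Y. Kim \cite{Ki} under a regularity assumption on the Bergman kernel. For other results with conditions on the orbit or the dimension, see \cite{NND}, \cite{So} and the references there.

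A second motivation comes from the local theory. Kol\'a\v r and Meylan \cite{KM}, continuing \cite{KMZ}, classified the holomorphically nondegenerate polynomial models of finite multitype with nonlinearizable symmetries. In their list, the balanced models $\im w=P(z)$ are those with a symmetry of the highest weight, namely
\begin{equation}\label{H0}
H_0=w\Big(w\pa_w+\sum_j\lambda_jz_j\pa_{z_j}\Big).
\end{equation}
We show that this one symmetry is the source of all noncompactness, although we start without a polynomial model.

Recall that a smoothly bounded domain satisfies \emph{Condition R} if its Bergman projection preserves $C^\infty(\ov\Om)$. Our main result is the following.

\begin{Thm}\label{main}
Let $\Om\subset\C^N$, $N\ge2$, be a bounded pseudoconvex domain with $C^\infty$ boundary which satisfies Condition R. If $\Aut(\Om)$ is noncompact, there is a biholomorphism of $\Om$ onto a polynomial ellipsoid, and it extends to a diffeomorphism of the closures. In particular, every point of $\pa\Om$ is of finite type.
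\end{Thm}

Condition R is known for large classes of domains with points of infinite type. We obtain both conjectures for all of these classes.

\begin{Cor}\label{classes}
Let $\Om\subset\C^N$ be a smoothly bounded pseudoconvex domain with one of the following properties:
\begin{enumerate}
\item it has a defining function which is plurisubharmonic on $\pa\Om$ (for instance, it is convex);
\item $\pa\Om$ has Catlin's property (P) (for instance, it is of finite type);
\item the points of infinite type form a set of two-dimensional Hausdorff measure zero.
\end{enumerate}
Then either $\Aut(\Om)$ is compact, or $\Om$ is of finite type and biholomorphic to a polynomial ellipsoid.
\end{Cor}

Condition R fails on worm domains \cite{Ch}, and we do not prove the Greene--Krantz conjecture without it. It is, however, necessary for the conclusion of Theorem \ref{main}.

\begin{Cor}\label{equiv}
For a smoothly bounded pseudoconvex domain with noncompact automorphism group, the following are equivalent: it satisfies Condition R; it is of finite type; it is biholomorphic to a polynomial ellipsoid.
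\end{Cor}

The link with the local theory is our last result, from which the others follow.

\begin{Thm}\label{normal}
Under the assumptions of Theorem \ref{main}, there is a complete holomorphic vector field $H$ on $\Om$, smooth on $\ov\Om$, whose flow $h_t$ converges to a point $q\in\pa\Om$ as $t\to\pm\infty$. In suitable formal holomorphic coordinates at $q$, the Taylor series of $H$ is \eqref{H0}, and that of a defining function is a positive unit times $P(z)-\im w$, with $P$ balanced.
\end{Thm}

The plan of producing a vector field from a divergent sequence and studying it at a fixed point is due to Bedford and Pinchuk, and our last step is Pinchuk's scaling. The use of the Bergman kernel to control divergent sequences goes back to Bell \cite{Be2}. Here we differentiate its transformation law in both variables, which yields the 2-jet of $H$. Siu's theorem on Lelong numbers then excludes limits along analytic discs. Finally, the time a trajectory needs to reach the boundary turns out to have finite Hermitian rank, and this determines the model.

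Section 2 collects the known results that we use. The field $H$ is constructed in Section 3. Sections 4, 5 and 6 compute its 2-jet, its time function and the model. Section 7 contains the proofs of the results above.

\section{Preliminaries}

From now on $\Om$ is as in Theorem \ref{main}, $N=n+1$ and $M=\pa\Om$. We write $\delta$ for the distance to $M$, and $\rho$ for a defining function equal to the signed distance near $M$. Near a given $q\in M$ we use unitary coordinates $x=(z,w)$ centered at $q$, with
\[
\rho=-\im w+O(|x|^2),\qquad u=\re w .
\]
The complex Jacobian of a map $f$ is $Jf$. For a holomorphic vector field $Y$ we put $\cL_YF=YF+F\dv Y$; this is the Lie derivative of the form $F\,dx_1\wedge\dots\wedge dx_N$. We call $Y$ \emph{complete} if $\dot x=Y(x)$ is solvable for all real times, and \emph{tangent} if $\re Y\rho=0$ on $M$. By H. Cartan's theorem, the complete fields on $\Om$ form a real Lie algebra. The letters $c,C$ denote positive constants which may change.

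A holomorphic function $F$ is \emph{tempered} if $\delta^mF$ is bounded for some $m$. It then has a distribution boundary value, with wave front set in a fixed half of the characteristic line bundle of $M$ (see \cite{BCH}). For $\varphi\in C^\infty(\ov\Om)$, the limit $\langle F,\varphi\rangle=\lim_{s\to0}\int_{\rho<-s}F\bar\varphi$ exists, and
\begin{equation}\label{pair}
|\langle F,\varphi\rangle|\le C\sup(\delta^m|F|)\,\|\varphi\|_{C^{m'}},\qquad m'=m'(m).
\end{equation}
These statements are local.

Let $K$ be the Bergman kernel, and $A^\infty$ the space of holomorphic functions smooth on $\ov\Om$. We use the following consequences of Condition R (\cite{BL}, \cite{BB}).
\begin{itemize}
\item[(R1)] $K\in C^\infty(\Om\times\ov\Om)$, and $|\pa^\alpha_{\bar\zeta}K(x,\zeta)|\le C_\alpha\delta(x)^{-m_\alpha}$.
\item[(R2)] A tempered holomorphic function orthogonal to $A^\infty$ is zero. The functions $K(\cdot,\zeta)$, $\zeta\in\Om$, span a dense subspace of $A^\infty$.
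\end{itemize}
Since $A^\infty$ contains the polynomials, (R2) and the identity theorem give:
\begin{itemize}
\item[(R3)] The functions $\pa^\alpha_{\bar\zeta}K(\cdot,q)$, for all $\alpha$ and all $q\in\ov\Om$, are linearly independent. For fixed $x_0\in\Om$, linear combinations of the $\pa^\alpha_{\bar\zeta}K(\cdot,x_0)$ realize every finite holomorphic jet at any given point of $\ov\Om$.
\end{itemize}

Our vector field will be multivalued at first. Let $\tO\to\Om$ be the covering with group $\Gamma=H_1(\Om,\mathbb Z)/\text{torsion}\cong\mathbb Z^d$. It is Stein, it extends over $\ov\Om$, and we give it the coordinates of $\C^N$. There are holomorphic functions $G_1,\dots,G_d$ on $\tO$, smooth up to the boundary, with
\begin{equation}\label{G}
G_l\circ\gamma=G_l+\gamma_l,\qquad \gamma\in\mathbb Z^d .
\end{equation}
Indeed, take a closed real 1-form $\omega$ on $\ov\Om$ with these periods. By Kohn's theorem \cite{Ko}, $\bar\pa v=\omega^{0,1}$ has a solution $v\in C^\infty(\ov\Om)$, and we put $G_l=\int\omega-v$.

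If $Y$ is complete on a Stein manifold, its trajectory through $x$ extends to complex times in a maximal strip $-T^-(x)<\im\tau<T^+(x)$. By a theorem of Forstneri\v c \cite{Fo}, each of the positive functions $T^\pm$ is plurisuperharmonic or identically $+\infty$.

We also use Glaeser's inequality: a nonnegative $C^2$ function satisfies $|d\varphi|^2\le C\varphi$ locally, with $C$ controlled by its $C^2$ norm.

\section{Constructing the vector field $H$}

Let $f_j\in\Aut(\Om)$ leave every compact subset of the group, and let $g_j=f_j^{-1}$. We pass to subsequences without comment. By Cartan's theorem, $f_j\to f$ and $g_j\to g$, where $f,g$ are holomorphic maps with values in $M$. Fix a closed ball $B\subset\Om$ and put
\[
1/\eps_j=\max_B\|(df_j)^{-1}\|,\qquad 1/\eps'_j=\max_B\|(dg_j)^{-1}\| .
\]
Then $\eps_j,\eps'_j\to0$. The first lemma is a form of a known property of complex manifolds in pseudoconvex boundaries (see \cite{BF}).

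\begin{Lem}
Locally, the covector $\ell=(\pa\rho)\circ f$ is a positive function times a holomorphic covector.
\end{Lem}

\begin{proof}
As the real parameter $s$ tends to $0$, the function $s^{-1}\rho(f(x)+sv)$ converges smoothly to $2\re\ell(x)v$. Using both signs of $s$, we see that the hypersurface $\{\re\ell(x)v=0\}\subset\Om\times\C^N$ is Levi flat. At $v=0$ this says that $\bar\pa\ell$ annihilates $\ker\ell$. Hence $\ell$ is locally a positive multiple of $e^{i\phi}\ell_0$, with $\ell_0$ holomorphic and $\phi$ real. An open part of the hypersurface is given by $\arg(\ell_0v)=\pi/2-\phi(x)$. So $\phi$ is pluriharmonic, and $e^{i\phi}$ can be absorbed into $\ell_0$ up to a positive factor.
\end{proof}

This holomorphic covector is unique up to a positive constant. We thus get a holomorphic covector $\theta$ on $\tO$ which is a positive multiple of $-2i\ell$, and a character $\chi:\Gamma\to\mathbb R_{>0}$ with $\theta\circ\gamma=\chi(\gamma)^{-1}\theta$. A vector $v$ points into $\Om$ at $f(x)$ exactly when $\im\theta(x)v>0$.

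\begin{Pro}\label{field}
There is a complete holomorphic field $H\not\equiv0$ on $\tO$, with $T^+\equiv\infty$, such that
\[
\eps_j(df_j)^{-1}v\to(\theta v)H
\]
locally uniformly for every $v\in\C^N$. Moreover $H\circ\gamma=\chi(\gamma)H$, and $\theta$ is constant along the trajectories of $H$.
\end{Pro}

\begin{proof}
Consider the bounded holomorphic maps
\begin{equation}\label{Psi}
\Psi_j(x,v)=g_j\big(f_j(x)+\eps_jv\big).
\end{equation}
For large $j$ they are defined on any given compact subset of the connected set $U=\{\re\ell(x)v<0\}$. By the choice of $\eps_j$, they are also defined for $x\in\frac12B$ and $|v|<c$, with $|\Psi_j-x|\le|v|$ there. Let $\Psi$ be a limit on $U$. Then $\det d_x\Psi\not\equiv0$, so it has no zeros, by Hurwitz's theorem. Hence $\Psi$ is open and takes values in $\Om$. It follows that
\[
\eps_j(df_j)^{-1}=(d_x\Psi_j)^{-1}d_v\Psi_j
\]
converges locally uniformly on $\Om$. The limit has norm $1$ somewhere on $B$.

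By Liouville's theorem, $\Psi(x,v)$ depends on $v$ only through $\ell(x)v$. So the limit has the form $v\mapsto(\theta v)H$. Applying $df_j$ gives $Hf=0$. Thus $\ell$ is constant along complex trajectories of $H$, and so is its holomorphic positive multiple $i\theta$.

The curve $t\mapsto\Psi_j(x,tv)$ is the trajectory of $\eps_j(df_j)^{-1}v$ from $x$. In the limit, $\Psi(x,v)$ lifts to the point $h_\tau(x)$ reached by the flow of $H$ at time $\tau=\theta(x)v$. So $h_\tau$ is defined on all of $\tO$ for $\im\tau>0$. For small $s>0$, the curve $t\mapsto h_{t+is}(h_{-is}x)$ is a trajectory through $x$ defined for all real $t$.
\end{proof}

Choose a real linear combination $G$ of the functions \eqref{G} with $G\circ\gamma=G+\log\chi(\gamma)$. Then $\widehat H=e^{-G}H$ is a vector field on $\Om$. Local branches of $H$ differ by positive constants, and in local arguments we fix one of them.

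\begin{Pro}\label{smooth}
The field $H$ is smooth up to the boundary and tangent.
\end{Pro}

\begin{proof}
The function $|e^G|T^-$ is $\Gamma$-invariant, so the Hopf lemma gives $T^-\ge c\delta|e^{-G}|$. By the Cauchy estimates, $\widehat H$ is tempered. For $F$ bounded and holomorphic on $\tO$, put $U_tF=(F\circ h_t)Jh_t$. The same estimates give, for all real $t$,
\begin{equation}\label{Ut}
|\pa_t^kU_tF|\le C_k|e^{kG}|\,\delta^{-N-k}.
\end{equation}

The functions $\im G_l$ are bounded. Hence $Q=\exp(-\sum G_l^2)$ and all its derivatives decay faster than any exponential of $|\gamma|$ on the translates of a fundamental domain. Let $F_k=Qp_k$, where $p_1,p_2$ are holomorphic polynomials. Since $U_t$ is unitary on $L^2(\tO)$,
\[
\langle U_tF_1,F_2\rangle=\ov{\langle U_{-t}F_2,F_1\rangle}.
\]
By \eqref{pair} and \eqref{Ut}, applied with a partition of unity lifted from $\ov\Om$, we may differentiate at $t=0$. As $\cL_HF=\dv(FH)$, the divergence theorem gives
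\[
\int_{\pa\tO}p_1\bar p_2\,|Q|^2\re(H\rho)\,d\sigma=0,
\]
where $H\rho$ is a distribution. Summing over $\Gamma$, we get a distribution on $M$ which is locally a smooth positive function times $\re(H\rho)$. It annihilates all $p_1\bar p_2$, which span a dense subspace of $C^\infty(M)$. Thus $H\rho=-\ov{H\rho}$ on the boundary. The wave front sets of the two sides lie in opposite half-lines, so $H\rho$ is smooth there.

Now let $F\in A^\infty$. The function $\cL_H(e^{-G}F)$ is single-valued and tempered. For $F'\in A^\infty$,
\[
\langle\cL_H(e^{-G}F),F'\rangle=\int_MF\,(\widehat H\rho)\,\ov{F'}\,d\sigma=\int_\Om\varphi\,\ov{F'} .
\]
Here $\varphi=4\sum_k\pa_{x_k}(\psi\rho_{\bar x_k})$, and $\psi\in C^\infty(\ov\Om)$ extends $F\widehat H\rho|_M$. By (R2), $\cL_H(e^{-G}F)$ is the Bergman projection of $\varphi$, so it lies in $A^\infty$. Hence so does $\widehat Hx_k=\cL_H(e^{-G}x_k)-x_k\cL_H(e^{-G})$.
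\end{proof}

We define the real function $a$ on the boundary by
\[
H\rho=\tfrac i2a .
\]
Since the forward flow of $iH$ never leaves the domain, $a\ge0$. We extend $H$ smoothly across the boundary. Then $\bar\pa H$ and its derivatives vanish for $\rho\le0$, and are $O(\rho^k)$ for every $k$.

\section{Computing the 2-jet of $H$}

Exchanging $f_j$ and $g_j$ if necessary, we assume in this section that
\begin{equation}\label{order}
\eps_j\le\eps_j' .
\end{equation}
Our starting point is the transformation law
\begin{equation}\label{law}
Jf_j(x)\,K(f_j(x),\zeta)=K(x,g_j(\zeta))\,\ov{Jg_j(\zeta)} .
\end{equation}
By (R3), we have $K(f(\cdot),\zeta)\not\equiv0$ for $\zeta$ in a dense subset of $\Om$.

\begin{Lem}\label{jets}
Let $\zeta$ be such a point and $q=g(\zeta)$. For every formal power series $F\in\C[[x]]$ at $q$ and every $m$,
\[
\cL_H^mF=\mathrm{const}\cdot w^m+O(|x|^{m+1}).
\]
\end{Lem}

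\begin{proof}
Let $D_v$ and $D'_v$ be the operators $\cL$ of the fields $\eps_j(df_j)^{-1}v$ and $\eps_j(dg_j)^{-1}v$. Then $D_v(Jf_j\cdot F\circ f_j)=\eps_jJf_j\cdot(\pa_vF)\circ f_j$, and similarly for $D'_v$. Differentiating \eqref{law} in both variables, we obtain
\begin{multline*}
D_e^m\big[(\pa_{\bar v_1}\cdots\pa_{\bar v_k}K)(x,g_j(\zeta))\big]\\
=\eps_j^{m-k}\,\frac{Jf_j(x)}{\ov{Jg_j(\zeta)}}\ \ov{D'_{v_1}}\cdots\ov{D'_{v_k}}\big[(\pa_e^mK)(f_j(x),\zeta)\big].
\end{multline*}
By \eqref{law}, the quotient of Jacobians is bounded wherever $K(f(x),\zeta)\neq0$. Since $H\theta=0$, we have $D_e^m\to(\theta e)^m\cL_H^m$.

Let $H',\theta'$ be given by Proposition \ref{field} for the sequence $g_j$. By \eqref{order}, $D'_{v_1}\cdots D'_{v_k}$ converges to a constant times $(\theta'v_1)\cdots(\theta'v_k)\cL_{H'}^k$. Therefore, writing $\Delta=\pa_{v_1}\cdots\pa_{v_k}$ for derivatives in the second variable,
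\begin{equation}\label{kill}
\cL_H^m\,\ov\Delta K(\cdot,q)=0\quad\text{if }k<m,\ \text{ or if }k=m\text{ and }dw(v_1)=0 .
\end{equation}

Let $F$ be a polynomial. Then $\cL_H^m(e^{-mG}F)\in A^\infty$, and for $\xi\in\Om$,
\[
\Delta\cL_H^m(e^{-mG}F)(\xi)=(-1)^m\int_\Om e^{-mG}F\ \ov{\cL_H^m\ov\Delta K(\cdot,\xi)} .
\]
Here we used the reproducing property and integrated by parts $m$ times. All integrands are single-valued because $\chi$ is real, and the boundary terms cancel because $H$ is tangent. In the cases \eqref{kill}, the right side tends to $0$ as $\xi\to q$, by (R1) and \eqref{pair}. Since the functions $e^{-mG}F$ realize all finite jets at $q$, the lemma follows.
\end{proof}

In particular $H(q)=0$ and $dH(q)$ has rank at most one. The next lemma will exclude rank one. We write $\Lambda^2dH$ for the collection of $2\times2$ minors of the holomorphic Jacobi matrix $dH$.

\begin{Lem}\label{nocurve}
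Let $x\in M$, $e\in\C^N$ and $V=\pa_eH$, with $V(x)\ne0$. Then $F=(H,\Lambda^2dH)$ does not vanish identically on the formal integral curve of $V$ through $x$.
\end{Lem}

\begin{proof}
Let $S$ be the set of points where this fails for some $e$, and suppose $S\neq\emptyset$. Along such a curve the columns of $dH$ are proportional. So at $x\in S$ we have $V^kF(x)=0$ for all $k\geq0$ and all $e$ with $V(x)\ne0$. Hence $S$ is closed in $M\cap\{dH\ne0\}$. On $\ov S$ we have $d\widehat H=e^{-G}dH$. Thus the function $\|d\widehat H\|^2e^{|x|^2}$ attains its supremum over $S$ at some $x_*\in S$. Choose $V$ with $V(x_*)\ne0$.

Write $2\re H\rho=\mu\rho$ with $\mu$ smooth, so that $|\mu\rho|\le C|H|$. Applying $\pa_e$ gives $|V\rho|\le C(|\mu|+|H|+|\rho|)$. Therefore
\begin{equation}\label{rhoV}
|\rho\,V\rho|\le C(|H|+\rho^2).
\end{equation}
For small $\sigma\in\C$, let $\phi(\sigma)$ be the value at time $1$ of the solution of $\dot x=\sigma V(x)$, $x(0)=x_*$. The map $\phi$ is smooth, and its Taylor series at $0$ is the formal integral curve. So $\Phi=F\circ\phi$ is flat at $0$. By \eqref{rhoV} and Gronwall's lemma,
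\[
R(\sigma):=\max_{0\le t\le1}\rho(\phi(t\sigma))^2\le C\int_0^1|\Phi(t\sigma)|\,dt .
\]
Since $\bar\pa V$ and $\bar\pa F$ are $O(\rho^2)$, the variational equation gives $|\bar\pa\phi|\le CR$, and then $|\bar\pa\Phi|\le CR$.

We now apply Carleman's argument in $L^2(|\sigma|<2\eta)$. For $k\ge1$ and $t\le 1$ we have $\|\sigma^{-k}\Phi(t\sigma)\|\le\|\sigma^{-k}\Phi\|$. For compactly supported $v$ we have $\|v\|\le C\eta\|\bar\pa v\|$. Take for $v$ the product of $\sigma^{-k}\Phi$ and a cutoff function equal to $1$ on $|\sigma|\le\eta$. We get
\[
\|\sigma^{-k}\Phi\|\le C\eta\|\sigma^{-k}\Phi\|+C_\eta\,\eta^{-k},
\]
with constants independent of $k$. Fixing $\eta$ small and letting $k\to\infty$, we find $\Phi=0$ for $|\sigma|<\eta$.

Hence $R=0$ there, and $\phi$ is a holomorphic integral curve of $V$ contained in $S$. Along it, $\log\|d\widehat H\|^2+|x|^2$ is strictly subharmonic. This contradicts the choice of $x_*$.
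\end{proof}

\begin{Lem}\label{nu}
Let $Y\not\equiv0$ be complete on $\tO$, smooth up to the boundary and tangent. Suppose that $Y=O(|x|^2)$ at a boundary point $q$. Then $Yw=\nu w^2+O(|x|^3)$, where $\nu=\nu(Y)$ is real and nonzero.
\end{Lem}

\begin{proof}
Let $Y_2$ be the quadratic part of $Y$. By tangency, $Y_2w$ is real when $w$ is real, so $Y_2w=\nu w^2$ with $\nu\in\mathbb R$. Suppose that $\nu=0$.

By Liouville's theorem, one of the functions $T^\pm$ of $Y$, call it $T$, is not identically $\infty$. The functions $T_\eta(x)=\eta T(\eta x)$ are positive and plurisuperharmonic on sets which exhaust $\{\im w>0\}$ as $\eta\to0$. The fields $Y_\eta(x)=\eta^{-2}Y(\eta x)$ converge to $Y_2$, and $Y_\eta T_\eta=\pm i/2$ in the sense of distributions. An $L^1_{\rm loc}$ limit of the $T_\eta$ would be nonnegative and plurisuperharmonic, hence independent of $z$. It would then be annihilated by $Y_2$, which is impossible. So $T_\eta\to\infty$ locally uniformly.

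For $|z|<1$, the disc $\{s(z,i):|s-c|<c\}$ lies in $\Om$ if $c$ is small. On its subdisc $|s-\eta|\le\eta/2$ we have $\eta T\to\infty$ uniformly. Seen from a fixed point of the disc, this subdisc has harmonic measure at least a constant times $\eta$. Hence $T=\infty$ on all these discs. They fill an open set, a contradiction.
\end{proof}

\begin{Lem}\label{finite}
The set $\Sigma=\{x\in\ov\Om:H(x)=0,\ dH(x)=0\}$ is finite.
\end{Lem}

\begin{proof}
Since $\Sigma$ is compact, it suffices to show that it is a complex analytic set near each of its points $q$. This is clear for $q\in\Om$. Let $q\in M$ and $F=(H,dH)$.

Take $x\to q$ with $s=\rho(x)>0$. There is a point $x'=x+(0,\omega)\in M$ with $\omega=(1+i)s+o(s)$. By Taylor's formula at $x$,
\[
H(x')=\tfrac12\omega^2\pa_w^2H(q)+o(s^2)+O(|F(x)|).
\]
Tangency at $x'$ gives $\nu s^2=o(s^2)+O(|F(x)|)$. By Lemma \ref{nu}, we conclude that $\rho^2\le C|F|$ outside $\Om$ near $q$.

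So, in a full neighborhood of $q$, we have $\Sigma=\{F=0\}$ and $|\bar\pa F|+|\pa\bar\pa F|\le C|F|^2$. Direct differentiation and the Cauchy--Schwarz inequality bound the complex Hessian of $\log(|F|^2+\eta)$ from below by
\[
-C\,\frac{|F|\,|\pa\bar\pa F|+|\pa F|\,|\bar\pa F|}{|F|^2+\eta}\ge-C' ,
\]
uniformly in $\eta>0$. Hence $\log|F|^2+C'|x|^2$ is plurisubharmonic. Its Lelong number is at least $2$ on $\Sigma$ and zero elsewhere. By Siu's theorem \cite{Si}, the upper level sets of Lelong numbers are analytic.
\end{proof}

\begin{Pro}\label{two}
The maps $f$ and $g$ are constants $p$ and $q$, so that $\chi=1$ and $H$ is a field on $\Om$. The functions $K(\cdot,p)$ and $K(\cdot,q)$ have no zeros. For $x_0\in\Om$, the quotients $Jf_j/Jf_j(x_0)$ and $Jg_j/Jg_j(x_0)$ converge to functions without zeros. At $q$,
\[
H=wE_1+O(|x|^3),
\]
where $E_1$ is a linear vector field with $E_1w=\nu w$, $\nu>0$.
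\end{Pro}

\begin{proof}
Let $q$ be as in Lemma \ref{jets}. The formal flow of $H$ at $q$ is $h_\tau(x)=e^{\tau\cL_H}x/e^{\tau\cL_H}1$. By that lemma,
\[
h_{\tau/\eta}(\eta x)=\phi(\tau w)+\eta\,\phi_1(\tau,x)+O(\eta^2)
\]
is a formal power series in $(\tau,x,\eta)$, with $\phi(0)=0$ and $\phi_1(0,x)=x$. Substituting into the equation of the flow, we get
\[
H\circ\phi=0,\qquad w\phi'(\tau w)=dH(\phi(\tau w))\,\phi_1(\tau,x).
\]
In particular $dH(q)x=w\phi'(0)$. Differentiating in $z$ shows that $dH$ has rank at most one along $\phi$. If $\phi'(0)\ne0$, then $\phi$ is, up to its parametrization, an integral curve of $\pa_wH$, contrary to Lemma \ref{nocurve}. So $q\in\Sigma$. This holds for a dense set of $\zeta$, hence $g$ is constant by Lemma \ref{finite}.

By \eqref{law}, $Jf_j(x)/\ov{Jg_j(\zeta)}$ converges to $K(x,q)/K(f(x),\zeta)$ where the denominator is nonzero. So the functions $K(f(x),\cdot)$ are proportional for $x$ in an open set, and $f$ is constant by (R3). The same convergence and Hurwitz's theorem give the statements on zeros and Jacobians.

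Since $a\ge0$, we have $\nu>0$. It remains to show that $\pa_v^2H(q)=0$ when $dw(v)=0$. Let $\zeta$ be the center of $B$ and $q_j=g_j(\zeta)$. The set $g_j(B)$ contains a ball of radius $c\eps_j'\ge c\eps_j$ about $q_j$. Choose $v_j\to v$ with $\pa\rho(q_j)v_j=0$. Then $q_j(s)=q_j+s\sqrt{\eps_j}\,v_j$ lies in $\Om$ for $|s|<c$. The maps $\psi_j(s)=f_j(q_j(s))$ are bounded and $\psi_j(0)=\zeta$, so we may assume that they converge.

Put $X_j=\eps_j(df_j)^{-1}e$ with $\theta e=1$. Take the logarithm of \eqref{law} at $(x,\psi_j(s))$, apply $X_j$ in $x$ and $\pa_{\bar s}^2$ at $s=0$, and divide by $\eps_j$. This gives
\[
X_j\,\pa_{\bar v_j}^2\log K(x,q_j)=\pa_{\bar s}^2\big[(\pa_e\log K)(f_j(x),\psi_j(s))\big]_{s=0}.
\]
As $f$ is constant, $H\pa_{\bar v}^2\log K(x,q)$ does not depend on $x$. On the other hand, the invariance of $K$ under the flow gives
\[
(H_x+\ov H_\zeta)\log K(x,\zeta)+\dv H(x)+\ov{\dv H(\zeta)}=0 .
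\]
Apply $\pa_{\bar v}^2$ at $\zeta=q$. With $v'=\pa_v^2H(q)$, we find that $\pa_{\bar v'}K(\cdot,q)$ is a multiple of $K(\cdot,q)$. So $v'=0$ by (R3).
\end{proof}

The sequence $f_j$ was arbitrary. Hence \emph{every limit of a divergent sequence of automorphisms is constant}.

\section{Computing the time function}

We fix $H$ and $q$ as in Proposition \ref{two}, and rescale $H$ so that $\nu=1$. Its \emph{time function} is $r=-T^-$. It satisfies $r\circ h_\tau=r-\im\tau$, that is, $Hr=i/2$. Near a boundary point where $a>0$, the field $iH$ is transversal to $M$. There $r$ is smooth up to the boundary and is a defining function.

\begin{Lem}\label{axis}
The eigenvalues of $E_1$ have positive real parts. There is $x_0\in\Om$ such that, as $t\to\pm\infty$, the difference $h_t(x_0)-q$ and each derivative of $h_t$ at $x_0$ are bounded by negative powers of $|t|$, while $|Jh_t(x_0)|\ge|t|^{-C}$.
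\end{Lem}

\begin{proof}
Write $E_1=w\pa_w+(Az+bw)\pa_z$. Choose $\kappa\in(\frac23,1)$ different from the real parts of the eigenvalues of $A$. In the variables $y=(-\tau w-1,\ \tau^\kappa z)$, the equation $dx/d\tau=H(x)$ becomes
\begin{equation}\label{ode}
\tau\frac{dy}{d\tau}=Ly+\varphi(\tau,y),\qquad L=\begin{pmatrix}-1&0\\0&\kappa-A\end{pmatrix}.
\end{equation}
Here $\varphi$ is a quadratic form in $y$ plus terms of size $|\tau|^{2-3\kappa}$, $|\tau|^{\kappa-1}$ and $|\tau|^{1-2\kappa}$. These are $O(|\tau|^{-c})$, together with their derivatives in $y$.

The matrix $L$ is hyperbolic. By the Lyapunov--Perron method (see \cite[Chapter X]{Ha}), there is a solution $y=O(|\tau|^{-c})$ on a ray $\tau=is$, $s\ge s_0$. It lies in $\Om$, since $\im w\sim1/s$ and $|z|^2=o(1/s)$. Let $x_0$ be its initial point. Translating $\tau$ by $is_0$, we may take the solution to be $h_\tau(x_0)$. Gronwall's lemma along the arcs $|\tau|=\mathrm{const}$ extends the bound $y=O(|\tau|^{-c})$ to $\im\tau\ge0$. So $h_t(x_0)\to q$ at the required rate. Since limits are constant, $h_t\to q$ locally uniformly, and all derivatives of $h_t$ tend to $0$.

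We now work on one of the two real rays. Call a function \emph{expandable} if, for every $R$, it agrees up to $O(|t|^{-R})$ with a finite linear combination of terms $|t|^\mu(\log|t|)^l$, $\mu\in\C$. If $ty'=Ly+\psi$ and $\psi$ has such an expansion up to $O(|t|^{-R})$, then $y$ has one up to $O(|t|^{-R+\eta})$ for each $\eta>0$, by variation of constants.

Up to any power of $t$, the function $\varphi$ is a polynomial in $y$ with expandable coefficients. Also $d_y\varphi=O(|t|^{-c})$ for $y=O(|t|^{-c})$. So each substitution into \eqref{ode} improves the error by a fixed power, and our solution is expandable. Its derivatives with respect to the initial point satisfy linear equations
\[
ty'=(L+d_y\varphi)y+\psi ,
\]
where $\psi$ is a polynomial in the derivatives of lower order, with expandable coefficients. They grow at most polynomially, so the same iteration shows by induction that they are expandable. An expandable function which tends to $0$ is bounded by a negative power of $|t|$. This proves the claim on the derivatives of $h_t$.

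For first derivatives we have $\psi=0$, and Liouville's formula gives the lower bound for the Jacobian. Finally, let $Av=\mu v$, $v\neq0$. As $d_y\varphi=O(|t|^{-c})$, the linear equation has a solution $|t|^{\kappa-\mu}((0,v)+o(1))$; see \cite[Chapter X]{Ha}. Hence $\|dh_t(x_0)\|\ge c|t|^{-\re\mu}$, which forces $\re\mu>0$.
\end{proof}

\begin{Pro}\label{rank}
The function $r$ is a Hermitian form in finitely many holomorphic functions on $\Om$. Moreover, there are $x_j\in M$ and $\eps_j\to0$ such that
\begin{equation}\label{points}
|x_j-q|\le\eps_j^{c},\qquad a(x_j)=O(\eps_j),\qquad \lambda_{\min}(x_j)/\eps_j\to\infty,
\end{equation}
where $\lambda_{\min}$ is the least eigenvalue of the Levi form.
\end{Pro}

\begin{proof}
We apply Sections 3 and 4 to a new sequence $f_j=h_{t_j}$, $g_j=h_{-t_j}$. Here $|t_j|\to\infty$, and the signs are chosen so that \eqref{order} holds. Both limits equal $q$, and we take $\theta=dw$. The resulting field $H'$ is $O(|x|^2)$ at $q$, and Lemma \ref{nu} shows that $H'-\nu(H')H=0$. After multiplying $\eps_j$ by a positive constant, we thus have
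\[
X_j=\eps_j(df_j)^{-1}\pa_w\to H .
\]
By Lemma \ref{axis} and the convergence of the normalized Jacobians, $\eps_j\ge|t_j|^{-C}$.

Let $q_j=g_j(x_0)$, and put
\[
\varphi_\alpha=\frac{\pa^\alpha_{\bar\zeta}K(\cdot,x_0)}{K(\cdot,x_0)},\qquad
\Phi_{\beta,j}=\frac{\pa^\beta_{\bar\zeta}K(\cdot,q_j)}{K(\cdot,q_j)} .
\]
The $\varphi_\alpha$ are smooth near $q$. The $\Phi_{\beta,j}$ converge locally uniformly on $\Om$ to linearly independent holomorphic functions $\Phi_\beta$. Differentiating \eqref{law} at $\zeta=x_0$ gives
\begin{equation}\label{span}
\varphi_\alpha\circ f_j=\sum_{|\beta|\le|\alpha|}c_{\alpha\beta j}\Phi_{\beta,j}.
\end{equation}
The $\ov{c_{\alpha\beta j}}$ are polynomials in the derivatives of $g_j$ and of $Jg_j/Jg_j(x_0)$ at $x_0$. For $\beta\ne0$, each term contains a derivative of $g_j$, so it is bounded by a negative power of $|t_j|$. By (R3), some linear combinations of the $\varphi_\alpha$ form a coordinate system at $q$. As $\Phi_{0,j}=1$, it follows that $f_j-q=O(|t_j|^{-c})$ on compact sets. Hence $f_j-q=O(\eps_j^c)$ there,  with a new exponent $c$ independent of the compact set.

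Choose $k$ with $ck>1$. By (R3), $\rho$ is a Hermitian form in finitely many $\varphi_\alpha$, up to $O(|x|^k)$. By \eqref{span}, the function
\[
r_j=\rho\circ f_j/\eps_j
\]
is then a Hermitian form in a fixed finite set of the $\Phi_{\beta,j}$, up to an error which tends to $0$ in $C^\infty_{\rm loc}(\Om)$. The Cauchy estimate $\delta\|dg_j\|\le C$ gives $|r_j||X_j|\le C$. So the $r_j$ are bounded on a ball where $H\ne0$. The products $\Phi_\beta\ov{\Phi_{\beta'}}$ are linearly independent on that ball, so the coefficients of the forms are bounded. Thus $r_j$ converges in $C^\infty_{\rm loc}(\Om)$ to a Hermitian form $r_\infty\le0$ in the $\Phi_\beta$.

From $X_jr_j=\rho_w\circ f_j$ we get $Hr_\infty=i/2$. So $r_\infty(x)-\im\tau\le0$ whenever $h_\tau(x)$ is defined, that is, $r_\infty\le r$. Conversely, the maps $\Psi_j(x,(0,\tau))$ of \eqref{Psi} are eventually defined on each compact subset of $\{\im\tau>r_\infty(x)\}$. As in Proposition \ref{field}, their limit takes values in $\Om$, and it extends the flow. Hence $r=r_\infty$.

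The boundary has an open set of strongly pseudoconvex points. The function $a$ cannot vanish identically there, since differentiating $H\rho=0$ along CR vector fields would give $H=0$. Near such a point with $a>0$, choose $x\in\Om$ at which $\pa r\neq0$ and the complex Hessian of $r$ is positive definite on $\ker\pa r$. The same holds uniformly for $r_j$. So the complex Hessian of $\rho$ on $\ker\pa\rho$ at $f_j(x)$ is at least $c\eps_j\|df_j(x)\|^{-2}$.

Since $f_j$ preserves $H$, we also have $(H\rho)(f_j(x))=\eps_jHr_j(x)=O(\eps_j)$. The point $x_j\in M$ nearest to $f_j(x)$ is at distance $O(\eps_j)$ from it, and satisfies \eqref{points}.
\end{proof}

Parametrize $M$ near $q$ by $(z,u)$. Let $\Lambda$ be the Levi matrix in a smooth frame, and $D=\det\Lambda$. Note that $a(0,u)=u^2+O(u^3)$.

\begin{Lem}\label{coprime}
The Taylor series of $a$ and $D$ at $q$ have no common prime factor in $\C[[z,\bar z,u]]$. In particular, that of $D$ is nonzero.
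\end{Lem}

\begin{proof}
Write $x_j=(z_j,u_j)$. Apply Glaeser's inequality to $v^*\Lambda v$ for unit vectors $v$. By \eqref{points},
\[
v^*\Lambda(z_j,u)v=(1+o(1))\,v^*\Lambda(x_j)v\quad\text{for }|u-u_j|\le\sqrt{\eps_j},
\]
uniformly in $v$. So $D(z_j,u)/D(x_j)\to1$ on these intervals, and $D(x_j)\ge\eps_j^n$.

Let the subscript $k$ denote Taylor polynomials of degree $k$ at $q$. For large $k$, the error of replacing $D$ by $D_k$ on our intervals is $o(\eps_j^n)$. Since $D_k(z_j,\cdot)$ has bounded degree, for every $R$
\begin{equation}\label{disc}
D_k(z_j,u)/D(x_j)\to1\quad\text{uniformly for complex }u\text{ with }|u-u_j|\le R\sqrt{\eps_j}.
\end{equation}

Suppose that $\pi$ is a common prime factor. Then $\pi(0,u)$ has order one or two. So $\pi_k(z_j,\cdot)$ has a complex root $u_j^*=O(|z_j|^{1/2})$. For large $k$, both $a_k$ and $D_k$ are $o(\eps_j^n)$ at $(z_j,u_j^*)$. At $u_j$, the polynomial $a_k(z_j,\cdot)$ is $O(\eps_j)$, and its derivative is $O(\sqrt{\eps_j})$ by Glaeser's inequality. Its second derivative tends to $2$ on the segment $[u_j,u_j^*]$. Hence $u_j^*-u_j=O(\sqrt{\eps_j})$, contradicting \eqref{disc}.
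\end{proof}

\section{Computing the model}

In this section $\rho,H,a,D$ denote Taylor series at $q$, and $x,\bar x$ are independent variables. Let $\cA=\C[[x,\bar x]]$ and $\cO=\cA/(\rho)$. Solving $\rho=0$ as $\bar w=\Theta(x,\bar z)$, we identify $\cO=\C[[x,\bar z]]$ and $\cA=\cO[[\rho]]$. An irreducible element of $\C[[x]]$ remains prime in $\cO$. Up to units of $\cO$,
\begin{equation}\label{aD}
a=\Theta_x\cdot H,\qquad D=\det(\Theta_x,\pa_{\bar z_1}\Theta_x,\dots,\pa_{\bar z_n}\Theta_x).
\end{equation}

Let $\cK$ be the fraction field of $\cO$. Then $\cK[[\rho]]$ is the completion of the local ring $\cA_{(\rho)}$, so conjugation and all derivations of $\cA$ extend to it. An element of $\cK((\rho))$ annihilated by all $\pa_{\bar x_j}$ is a quotient of series in $x$. Indeed, it is independent of $\rho$, so it equals some $F_1/F_2\in\cK$ annihilated by $\pa_{\bar z}$. The coefficients of $F_1$ and $F_2$, as series in $\bar z$, are then proportional.

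The equation $Hr=i/2$ has a unique solution in $\rho\,\cK[[\rho]]$, namely
\begin{equation}\label{formal}
r=-\frac i2\sum_{k\ge1}\frac{(-\rho)^k}{k!}\Big(\frac1{H\rho}H\Big)^{k-1}\frac1{H\rho}=\frac\rho a+O(\rho^2).
\end{equation}
It is real. To see this, note that $(H+\ov H)r$ is divisible by $\rho$ and annihilated by $H$. So it vanishes, and $\bar r$ solves the same equation as $r$.

\begin{Lem}\label{split}
Up to a unit, every prime factor of $a$ in $\cO$ is a series in $x$ alone or in $\bar x$ alone.
\end{Lem}

\begin{proof}
By Proposition \ref{rank}, the matrix $(\pa_x^\alpha\pa_{\bar x}^\beta r)$ of the actual time function has rank less than some $R$ at every point. At boundary points with $a>0$, its entries are given by \eqref{formal}, applied to the smooth $\rho$ and $H$. So each minor of size $R$ has there the form $F/(H\rho)^l$, where $F$ is a universal polynomial in the derivatives of $\rho$ and $H$. Then $aF=0$ on $M$. Taking Taylor series, we see that the minors of size $R$ of the formal $r$ vanish modulo $\rho$. A derivative of such a minor is a sum of such minors, so they all vanish in $\cK[[\rho]]$.

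Choose a maximal set of rows independent over $\cK((\rho))$, with indices $\alpha_1,\dots,\alpha_s$. Any other row is a unique combination of these. Differentiating the relation in $\bar x$ shows that its coefficients are annihilated by $\pa_{\bar x}$. So there is a nonzero $\Delta\in\C[[x]]$ such that the $\C[[x]][1/\Delta]$-module spanned by the $\pa_x^{\alpha_i}r$ contains $r$ and is stable under $\pa_x$. Using also the conjugate statement, we find that all derivatives of $r$ lie in a finitely generated $\cA[1/\Delta\ov\Delta]$-submodule of $\cK[[\rho]]$.

Suppose that a prime factor $\pi$ of $a$ does not divide $\Delta(x)\ov\Delta(\bar x)$. Then the derivatives of $r$, reduced modulo $\rho$, have poles of bounded order along $\pi$. But in the coordinates $(x,\bar z,\rho)$ these reductions include all derivatives of $1/a$, whose pole orders are unbounded. So $\pi$ divides $\Delta(x)$ or $\ov\Delta(\bar x)$.
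\end{proof}

\begin{Lem}\label{euler}
After a formal change of coordinates tangent to the identity, we have $H=wE$, where $E$ is a formal vector field with linear part $E_1$ and $Ew=w$. Moreover, $w\bar wr$ lies in $\cA$, and equals $\rho$ times a unit with constant term $1$.
\end{Lem}

\begin{proof}
Since $a$ is real, Lemma \ref{split} gives a prime factor $\pi(x)$ of $a$, and $\bar\pi(\bar x)$ divides $a$ too. Differentiate the first formula of \eqref{aD} in $\bar z$. By Cramer's rule, $\pi$ divides $DH$, so it divides $H$ by Lemma \ref{coprime}. Since $E_1$ is invertible and $N\ge2$, the lowest order term of $\pi$ is a multiple of $w$. We take $\pi$, suitably normalized, as the new coordinate $w$. Then $H=wE$.

If $w$ and $\bar w$ were associated in $\cO$, then $w$ would divide $\Theta$, and hence $D$. So they are not. As $a$ has order two, $a$ is a unit times $w\bar w$. Thus
\[
E\rho=U_1\bar w+U_2\rho,
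\]
with $U_1,U_2\in\cA$ and $U_1$ a unit. Setting $x=0$ shows that $\rho(0,\bar x)$ is a unit times $\bar w$, so $\rho(x,0)$ is a unit times $w$. Setting $\bar x=0$ then shows that $Ew=\mu w$ for some $\mu\in\C[[x]]$, with $\mu(0)=1$.

In \eqref{formal} we have $(H\rho)^{-1}H=(E\rho)^{-1}E$ and $E(1/w)=-\mu/w$. So the only denominators in the series for $wr$ are powers of $E\rho$. Hence no derivative of $wr$, reduced modulo $\rho$, has a pole along a prime other than $\bar w$. By conjugation, the same holds for $\bar wr$ and the prime $w$. So $\tilde\rho=w\bar wr$ has no poles at all, and belongs to $\cA$. By \eqref{formal}, it is $\rho$ times a unit with constant term $1$.

The equation $Hr=i/2$ now reads
\begin{equation}\label{Eeq}
(E-\mu)\tilde\rho=\tfrac i2\bar w .
\end{equation}
Let $U(x)$ be the coefficient of the monomial $\bar w$ in $2i\tilde\rho$. Then $(E-\mu)U=-1$ and $U(0)=1$, so $H(-U/w)=1$. Replacing $w$ by $w/U$, we get $Hw=w^2$, that is, $\mu=1$.
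\end{proof}

\begin{Pro}\label{model}
There are formal coordinates in which $H$ is given by \eqref{H0} with all $\lambda_j>0$, and $\rho$ is a positive unit times $P(z)-\im w$, with $P$ balanced.
\end{Pro}

\begin{proof}
Put $P=w\bar wr+\im w$. By \eqref{Eeq} and reality, $EP=P=\ov EP$. So $w$ and the coefficients of $P$, as a series in $\bar x$, are eigenfunctions of $E$ with eigenvalue $1$. A formal holomorphic field which annihilates all of them is zero, because $D\ne0$.

By the formal Jordan decomposition, $E=E_s+E_n$, where $E_s$ is linear and diagonal in suitable formal coordinates, and $E_n$ commutes with it and is nilpotent on each jet space. The field $E_n$ annihilates all eigenfunctions of $E$, so $E_n=0$. We may keep the eigenfunction $w$ as a coordinate, so that $E=w\pa_w+\sum\lambda_jz_j\pa_{z_j}$. The field $\sum(\im\lambda_j)z_j\pa_{z_j}$ annihilates every monomial of weight $1$, so it vanishes too. By Lemma \ref{axis}, all $\lambda_j$ are positive. Therefore
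\[
P=P_0(z)+2\re\big(\bar wQ(z)\big)+b|w|^2,
\]
with $P_0$ balanced, $Q$ a holomorphic polynomial of weight $1$, and $b\in\mathbb R$.

Put $U=1+2iQ+ibw$, $w'=w/U$ and $z_j'=z_j/U^{\lambda_j}$. Then $P_0(z')-\im w'=(P-\im w)/|U|^2$. Since $EU=U-1$, we have $Hw'=w'^2$ and $Hz_j'=\lambda_jw'z_j'$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{normal}]
The field $H$ is given by Propositions \ref{field}, \ref{smooth} and \ref{two}. Its flow converges to $q$ by Lemma \ref{axis}, since limits are constant. The coordinates are those of Proposition \ref{model}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Truncate the formal coordinates of Theorem \ref{normal}. For any $k$ we get holomorphic coordinates near $q$ in which
\[
H=H_0+O(|x|^k),\qquad \Om=\{P(z)-\im w+O(|x|^k)<0\}.
\]
We take $k$ large in terms of the weights. Let $\cD=\{(Z,W):\im W>P(Z)\}$, and put
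\[
\sigma_t(Z,W)=\Big(Z_1(W+t)^{-\lambda_1},\dots,Z_n(W+t)^{-\lambda_n},\ -\frac1{W+t}\Big),
\]
with arguments in $(-\pi/2,3\pi/2)$. Then $\sigma_t^*H_0=\pa_W$, and
\[
(P-\im w)\circ\sigma_t=\frac{P(Z)-\im W}{|W+t|^2}.
\]
So for large $t>0$, the map $\sigma_t$ sends any given compact subset of $\cD$ into $\Om$, and $\sigma_t^*H=\pa_W+O(t^{-2})$ there.

Fix a closed ball $B_0\subset\cD$ and a large $T$. Integrating the last estimate, we find that for all $t\ge T$,
\begin{equation}\label{shadow}
h_{t-T}\circ\sigma_T=\sigma_t\circ\psi_t\quad\text{on }B_0,
\end{equation}
with $\psi_t$ holomorphic and within $O(1/T)$ of the identity.

The maps $F_t=h_{-t}\circ\sigma_t$ are injective and bounded. A subsequence converges to some $F:\cD\to\ov\Om$. By \eqref{shadow}, $F_t\circ\psi_t=F_T$, so $JF\not\equiv0$. By Hurwitz's theorem, $F$ is injective and open, with values in $\Om$. If $P(Z)\le0$ for some $Z\ne0$, then $\cD$ contains the entire curve $s\mapsto(e^{\lambda_1s}Z_1,\dots,e^{\lambda_ns}Z_n,i)$, on which $F$ would be constant. Hence $P>0$ off the origin.

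We now show that $F$ is onto. Near $q$ we have $\Om\subset\{\im w>P(z)/2-|w|^2\}$. Since $h_t\to q$, the maps $S_t=\sigma_t^{-1}\circ h_t$ are eventually defined on each compact subset of $\Om$, with values in
\[
\{\im W>P(Z)/2-1\}.
\]
By \eqref{shadow}, $S_t\circ F_T=\psi_t$. So the last components of the $S_t$ are bounded at one point and take values in a half-plane. They are therefore locally bounded, and so are the other components, as $P>0$. A limit $S$ has $JS\not\equiv0$, hence is open. Its values lie in $\ov\cD$, because $\rho\circ h_t<0$, and thus in $\cD$. Passing to the limit in $F_t\circ S_t=\mathrm{id}$, we see that $F:\cD\to\Om$ is biholomorphic.

The Cayley transform
\[
w=\frac{W-i}{W+i},\qquad z_j=\Big(\frac2{W+i}\Big)^{\lambda_j}Z_j
\]
maps $\cD$ onto $\mathcal E_P$. This domain is bounded and pseudoconvex, with smooth real-analytic boundary. So it is of finite type (\cite{DF}, \cite{DA}) and satisfies Condition R \cite{Ca2}. A biholomorphism between two smoothly bounded domains with Condition R extends to a diffeomorphism of the closures \cite{BL}. Its Taylor series at boundary points are formal biholomorphisms, so $M$ is of finite type.
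\end{proof}

\begin{proof}[Proof of Corollary \ref{classes}]
Each of the three properties implies Condition R, by \cite{BS}, \cite{Ca1} and \cite{Bo} respectively. So Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{equiv}]
Finite type implies Condition R \cite{Ca2}, which implies equivalence to a polynomial ellipsoid by Theorem \ref{main}. A biholomorphism of smoothly bounded pseudoconvex domains extends to a diffeomorphism of the closures as soon as one of them satisfies Condition R \cite{Be1}. So a domain in our class which is biholomorphic to a polynomial ellipsoid is of finite type.
\end{proof}

\end{document}
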